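\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.2cm]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem (Main result)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\sE}{\mathsf E}
\newcommand{\sM}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Soft}{\textup{(Soft-$\chi$)}}
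\newcommand{\Reg}{\textup{(Reg-$f_0$)}}
\newcommand{\Foc}{\textup{(Foc-$T$)}}

\title{The Landau collision operator as the weak error\\ of deterministic Coulomb particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the leading term of the weak error in the mean-field limit of $N$ particles in $\R^3$ with Coulomb or gravitational interaction, softened at distance $N^{-\beta}$, $0<\beta<4/9$. The dynamics has no noise and the time interval is arbitrary. Unless the mean-field flow focuses a beam perfectly, the error is $(\beta\log N)/N$ times the linear response to the Landau collision operator. Likewise, the relative entropy of the $N$-particle law is asymptotic to $\beta\log N$ times Landau's entropy production.
\begin{center}\textbf{R\'esum\'e}\end{center}
Nous identifions le terme principal de l'erreur faible dans la limite de champ moyen de $N$ particules en interaction coulombienne ou gravitationnelle dans $\R^3$, r\'egularis\'ee \`a l'\'echelle $N^{-\beta}$, $0<\beta<4/9$. La dynamique est d\'eterministe et l'horizon de temps est arbitraire. En l'absence de focalisation parfaite, cette erreur, ainsi que l'entropie relative, est donn\'ee par l'op\'erateur de Landau muni de son logarithme coulombien.
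\end{abstract}

\section{Introduction}

Let $z=(x,v)$ denote a point of $\R^3\times\R^3$ and let $K(x)=\pm x/|x|^3$. The nonlinear Fokker--Planck equation with Coulomb drift and no diffusion is the Vlasov--Poisson equation
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+(K*\rho)\cdot\nabla_vf=0,\qquad \rho=\int f\,dv,\qquad f|_{t=0}=f_0 .
\end{equation}
It is the mean-field description of the particle system
\begin{equation}\label{Newton}
\dot x_l=v_l,\qquad \dot v_l=\frac1N\sum_{l'=1}^NK_r(x_l-x_{l'}),\qquad 1\le l\le N,
\end{equation}
where $K_r$ is the force $K$ softened at distance $r=N^{-\beta}$. The initial states $z_l(0)$ are independent with density $f_0$, and there is no other randomness. We write $\mu^N_t$ for the empirical measure, $F^N_t$ for the joint law of the particles, and $f^r$ for the solution of \eqref{VP} with $K_r$ in place of $K$.

Let $\Phi(\mu)=\mathsf g(\la\varphi_1,\mu\ra,\dots,\la\varphi_n,\mu\ra)$, with $\mathsf g\in C^2(\R^n)$ and $\varphi_1,\dots,\varphi_n\in C_b^\infty(\R^6)$. Its linear functional derivative is $\frac{\delta\Phi}{\delta m}=\sum_j\partial_j\mathsf g\,\varphi_j$. We are interested in the weak error $\bE\Phi(\mu_t^N)-\Phi(f^r_t)$. It is expressed through the solution $(\psi_s)_{0\le s\le t}$ of the backward equation
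\begin{equation}\label{back}
\partial_s\psi+v\cdot\nabla_x\psi+(K*\rho_s)\cdot\nabla_v\psi+\int K(x'-x)\cdot\nabla_v\psi_s(z')f_s(z')\,dz'=0,\qquad \psi_t=\frac{\delta\Phi}{\delta m}(f_t).
\end{equation}
In the notation of \cite{Tse}, $\psi_s$ is the derivative $\frac{\delta\mathcal U}{\delta m}(t-s,f_s)$ of $\Phi$ composed with the flow of \eqref{VP}, up to an additive constant. Put $\sM(w)=|w|^{-1}(I-w\otimes w/|w|^2)$, and let a prime denote evaluation at $(x,v')$. The Landau operator \cite{Landau} and its entropy production are
\begin{align*}
Q(f)&=2\pi\,\nabla_v\cdot\int\sM(v-v')\big(f'\nabla_vf-f(\nabla_vf)'\big)\,dv',\\
D(f)&=\pi\iiint\big(\nabla_v\log f-(\nabla_v\log f)'\big)\cdot\sM(v-v')\big(\nabla_v\log f-(\nabla_v\log f)'\big)ff'\,dx\,dv\,dv' .
\end{align*}
The following statement is contained in Theorem \ref{main}. Its assumptions are given in Section \ref{assumptions}.

\begin{theorem*}
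Let $T>0$, $0<\beta<4/9$ and $r=N^{-\beta}$. Assume \Soft, \Reg{} and \Foc. Then, for every $t\in[0,T]$, as $N\to\infty$,
\begin{align}
\bE\Phi(\mu^N_t)-\Phi(f^r_t)&=\frac{\beta\log N}{N}\int_0^t\la\psi_s,Q(f_s)\ra\,ds+o\Big(\frac{\log N}{N}\Big),\label{weak}\\
H\big(F^N_t\,\big|\,(f^r_t)^{\otimes N}\big)&=\beta\log N\int_0^tD(f_s)\,ds+o(\log N).\label{entropy}
\end{align}
Without \Foc, the two left-hand sides are $O(N^{-1}\log N)$ and $O(\log N)$ respectively.
\end{theorem*}

\subsection{Links with weak propagation of chaos and with kinetic theory}

For smooth drifts, the weak error of a McKean--Vlasov particle system has an expansion in powers of $1/N$ \cite{CST}. Its coefficients involve the higher order derivatives of $\mathcal U$, for which Tse \cite{Tse} gave a general formula. A version uniform in time is in \cite{DT}.

For the Coulomb force, the first coefficient of such an expansion diverges. Kinetic theory has long predicted what should replace it \cite{Landau,Chandra}: the right-hand side of \eqref{VP} should become $N^{-1}\log(1/r)\,Q(f)$, the factor $\log(1/r)$ being the Coulomb logarithm. By duality, the integral in \eqref{weak} is exactly the first order response of $\Phi(f_t)$ to the source $Q(f)$. Hence \eqref{weak} proves this prediction to first order, with its constant, for inhomogeneous data far from equilibrium. Formula \eqref{entropy} is the matching $H$-theorem. The entropy that the Landau operator produces equals, to leading order, the information that the reversible dynamics stores in correlations.

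Two limitations should be stated plainly. We do not remove the softening: it may be much smaller than the interparticle distance $N^{-1/3}$, but not as small as $N^{-4/9}$. Moreover $T$ is fixed, so collisions appear as a correction. The Landau equation on its own time scale $N/\log N$ is not derived here.

\subsection{Outline of the proof}

Let $R_t$ be the logarithm of the density of $F^N_t$ with respect to $(f^r_t)^{\otimes N}$, evaluated along the motion. Both $R_t$ and the weak error are given by time integrals of quadratic forms in $\mu^N-f^r$. As long as $R_t$ stays below a power of $\log N$, Liouville's theorem shows that, at each single time, centred $U$-statistics of the particles are nearly as small as for an independent sample.

Bounds at a single time lose a power of $r$, because they ignore the short duration of an encounter. We recover this loss with backward equations. The time integral of a $U$-statistic is replaced by a term at time zero, where independence is exact, and by time integrals of new $U$-statistics. The new ones are smaller by a power of $N$, or have lower order. Pairs with relative speed below $N^{-1/9}$ are left out of this iteration and estimated at a single time. The exponent $4/9$ comes from balancing the two kinds of pairs.

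After finitely many steps only one deterministic term matters. This improves the bound assumed on $R_t$, and a stopping argument closes the estimate. Finally, each dyadic distance between $r$ and $1$ makes the same contribution to the deterministic term, which produces the logarithm. At no point do we estimate the distance between a particle and its mean-field characteristic.

\subsection{Comparison with earlier work}

For smooth potentials, the $1/N$ correction to Vlasov dynamics is obtained in \cite{PPS,Duerinckx}. It is identified with the Lenard--Balescu operator, for homogeneous data on intermediate time scales, in \cite{Duerinckx,DSR}. In the weak coupling limit, a first order consistency result for the Landau equation is proved in \cite{BPS}. None of these works covers the Coulomb singularity.

For the Coulomb force, the results we know of concern the limit itself. On arbitrary time intervals it is proved for $\beta<1/3$ by Lazarovici and Pickl \cite{LP}, for $\beta<7/18$ by Gra{\ss} \cite{Grass}, and for $\beta<5/12$ by Feistl-Held and Pickl \cite{FP}. These authors compare trajectories, under different assumptions on the data. Our range of $\beta$ is larger than theirs. He and Lin \cite{HL1,HL2} have recently removed the softening altogether on a short time interval. Their trajectory errors have size $N^{-1/2+\epsilon}$, which does not resolve the collisional term. To our knowledge, \eqref{weak} is the first derivation of the nonlinear Landau operator and its Coulomb logarithm, as a correction to \eqref{VP}, from deterministic classical dynamics.

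Several ideas are borrowed. The identity for $R_t$ underlies the entropy method of Jabin and Wang \cite{JW}. Hierarchies of centred kernels, and the gain from averaging a singular force along the motion, are central to the duality method \cite{BDJ,DJ}, which reaches the two-dimensional Coulomb force. Pairs are sorted by relative velocity in \cite{Grass,FP}. The use of a family of linearised equations of increasing order follows \cite{Tse,CST}. What we add is their combination with the stopping argument, and a class of norms in which the iteration closes.

\subsection{Notations and main assumptions}

\subsubsection{Notations}
We write $\la z\ra=(1+|z|^2)^{1/2}$ and $\la\varphi,\mu\ra=\int\varphi\,d\mu$, and we identify a density with its measure. Relative entropy is $H(F|G)=\int F\log(F/G)$. The space $C_b^k$ consists of the functions whose derivatives up to order $k$ are bounded and continuous. Throughout,
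\[
L=(\log(1/r))^{1/2},
\]
and $N$ is large. Constants $C$ may depend on $T,\beta,f_0,\chi,\Phi$ and on the orders of the derivatives and kernels involved. They never depend on $N$ or on $t\le T$.

\subsubsection{Main assumptions}\label{assumptions}
\Soft{} is the condition that $K_r=K*\chi_r$, with $\chi_r=r^{-3}\chi(\cdot/r)$, where $\chi$ is smooth and radial, $\int\chi=1$, and $|\partial^\alpha\chi|\le C_\alpha\la x\ra^{-5-|\alpha|}$ for all $\alpha$. By Newton's theorem, $K_r(x)=K(x)\int_{|y|<|x|/r}\chi$. Hence $K_r$ is smooth and odd, and
\begin{equation}\label{Kbounds}
|\partial^\alpha K_r(x)|\le C(r+|x|)^{-2-|\alpha|},\qquad \|K_r-K\|_{L^1}\le Cr .
\end{equation}

\Reg{} is the condition that $f_0$ is a smooth positive probability density, $f_0\le C\la z\ra^{-20}$, and every derivative of $\log f_0$ of order at least one is bounded. Equation \eqref{VP} then has a global classical solution whose field is bounded on bounded time intervals \cite{Pfaff,LPe}.

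Let $X^\circ(u;s,x,v)$ be the position at time $u$ of the characteristic of \eqref{VP} that passes through $(x,v)$ at time $s$. \Foc{} is the condition that there is no perfect focusing:
\[
\text{for all }0\le s<u\le T\text{ and }x,\bar x\in\R^3,\text{ the set }\{v:X^\circ(u;s,x,v)=\bar x\}\text{ is Lebesgue null.}
\]
The first two assumptions are in force throughout the paper. The third is used only in Section \ref{last}.

\subsection{Examples}

Ordinary caustics are allowed by \Foc, as the following criteria show.

\begin{proposition}
Condition \Foc{} holds in each of the following cases.
\begin{enumerate}[(i)]
\item The matrix $\partial_vX^\circ(u;s,x,v)$ is never the zero matrix for $s<u$.
\item $T^2\sup_{s\le T}\|\nabla K*\rho_s\|_\infty<\pi^2$.
\item The field $K*\rho_s$ is real analytic in $x$, locally uniformly in $(s,x)$. Here $T$ is arbitrary.
\end{enumerate}
\end{proposition}

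\begin{proof}
The derivative of a $C^1$ map vanishes almost everywhere on each level set. This gives (i). In case (ii), let $J$ solve the Jacobi equation $\ddot J=(\nabla K*\rho)J$ and vanish at $s$ and $u$. Multiplying by $J$ and using Poincar\'e's inequality gives $J=0$, so (i) applies. In case (iii), the map $v\mapsto X^\circ(u;s,x,v)$ is analytic. It is not constant, because it differs from $x+(u-s)v$ by a bounded amount.
\end{proof}

\begin{example}[Plummer softening]
The choice $\chi=\frac3{4\pi}\la x\ra^{-5}$ gives $K_r(x)=\pm x(r^2+|x|^2)^{-3/2}$, the force commonly used in $N$-body simulations. Admissible data include $e^{u}\la z\ra^{-p}$ with $p\ge20$ and $e^{u-\la z\ra}$, after normalisation, for any $u\in C_b^\infty$.
\end{example}

\begin{example}[Softening of high order]
Let $\chi$ be compactly supported, with vanishing moments of orders $1,\dots,p-1$, where $p\beta\ge1$. By Lemma \ref{regular} and Taylor's formula, $\|f^r_t-f_t\|_{L^1}\le Cr^p\le C/N$. Then \eqref{weak} holds with the exact Vlasov--Poisson solution $f_t$ in place of $f^r_t$.
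\end{example}

\section{The first order linear derivative and its quadratic remainder}

\subsection{Analysis of the forward equation}

Let $E_s=K_r*\rho^r_s$ be the field of $f^r$, let $Z_s=(X_s,V_s)$ be its characteristic flow from time $0$, and put $b_s=-\nabla_v\log f^r_s$. The flow preserves volume and $f^r_s\circ Z_s=f_0$. The same objects for $f$ are denoted by $E^\circ$, $Z^\circ$, $b^\circ$.

\begin{lemma}\label{regular}
Uniformly in $s\le T$ and in small $r$, we have $f_s^r\le C\la z\ra^{-20}$, the field $E_s$ is bounded, and every derivative of order at least one of $E_s$, $Z_s$, $Z_s^{-1}$ and $\log f_s^r$ is bounded. The same is true for $f$. Moreover,
\[
\la z\ra^{20}|f^r_s-f_s|\le C\sup_{u\le T}\|\chi_r*E^\circ_u-E^\circ_u\|_\infty\le Cr,
\]
and $Z\to Z^\circ$, $b\to b^\circ$ uniformly as $r\to0$.
\end{lemma}

\begin{proof}
Suppose first that $E$ is bounded by a given constant on $[0,t]$. Then $\la Z_s(y)\ra$ is comparable to $\la y\ra$, which gives the decay of $f^r$. Let $d_j(s)$ be one plus the supremum of the $j$th derivatives of the flow maps between any two times in $[0,s]$. We have $|\nabla f^r_s|\le Cd_1f^r_s$. Since $\nabla E=\chi_r*\nabla K*\rho^r$, the usual logarithmic estimate gives $\|\nabla E_s\|_\infty\le C(1+\log d_1(s))$. Gronwall's lemma then bounds $d_1$.

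If $d_1,\dots,d_{j-1}$ are bounded, then $|\nabla^jf^r_s|\le Cd_jf^r_s$, and so $\|\nabla^jE_s\|_\infty\le Cd_j(s)$. The variational equation gives $d_j(s)\le C+C\int_0^sd_j$, so $d_j$ is bounded too. These estimates also apply to $f$, whose field is bounded.

Next, $f^r-f$ is transported by $Z$ with source $-(E-E^\circ)\cdot\nabla_vf$, and
\[
\|E_s-E_s^\circ\|_\infty\le\|\chi_r*E^\circ_s-E^\circ_s\|_\infty+C\|\la z\ra^{20}(f^r_s-f_s)\|_\infty .
\]
Gronwall's lemma gives the stated bound, and $\|E-E^\circ\|_\infty\le Cr$, as long as $\|E-E^\circ\|_\infty\le1$. For small $r$, continuity extends this to $[0,T]$. The uniform convergence of the flows follows, hence that of $\log f^r=\log f_0\circ Z^{-1}$, and that of $b$ by interpolation.
\end{proof}

We call the initial point $y\in\R^6$ of a characteristic its \emph{label}. For two labels $y,y'$, define
\[
\xi_s=X_s(y)-X_s(y'),\qquad \omega_s(y,y')=1+(r+|\xi_s|)^{-2},\qquad \Omega(y,y')=\int_0^T\omega_s(y,y')\,ds .
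\]
The next lemma contains all the geometry needed in Section \ref{higher}.

\begin{lemma}[Encounters]\label{encounters}
Uniformly in $y,y'$, $s\le T$, $\ell>0$ and $q\in(0,1]$,
\begin{gather}
\int_0^T|\dot\xi_s|\one_{|\xi_s|\le\ell}\,ds\le C\ell,\qquad \int_0^T\frac{|\dot\xi_s|\,ds}{(r+|\xi_s|)^2}\le\frac Cr,\label{arc}\\
\int\omega_s(y,y')f_0(dy')\le C,\qquad \int\Omega(y,y')^2f_0(dy')\le CL^2,\label{Omega}\\
\int_0^T\omega_s\one_{|\dot\xi_s|\ge q}\,ds\le\frac C{rq},\qquad \int\omega_s^2\one_{|\dot\xi_s|\le2q}\,f_0(dy')\le\frac{Cq^3}r.\label{fastslow}
\end{gather}
\end{lemma}

\begin{proof}
We have $|\ddot\xi|\le C_0|\xi|$. Divide $[0,T]$ into boundedly many intervals $I$ of length $\tau_0$, with $C_0\tau_0^2\le1/8$. We claim that
\begin{equation}\label{sojourn}
\big|\{u\in I:|\xi_u|\le\ell\}\big|\le4\ell/|\dot\xi_s|\qquad\text{whenever }s\in I\text{ and }|\xi_s|\le\ell .
\end{equation}
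This is clear if $\tau_0|\dot\xi_s|\le\ell$. Otherwise, Taylor's formula gives $\sup_I|\xi|\le2(\ell+\tau_0|\dot\xi_s|)\le4\tau_0|\dot\xi_s|$. Hence $|\dot\xi_u-\dot\xi_s|\le|\dot\xi_s|/2$ on $I$. The component of $\xi$ along $\dot\xi_s$ therefore increases at speed at least $|\dot\xi_s|/2$, which proves the claim.

Read as a bound on $|\dot\xi_s|$, inequality \eqref{sojourn} gives the first part of \eqref{arc}. Summing over dyadic $\ell\ge r$ gives the second part, and with it the first part of \eqref{fastslow}. The first part of \eqref{Omega} and the second part of \eqref{fastslow} follow from the change of variables $z'=Z_s(y')$ and the decay of $f^r_s$.

Summing \eqref{sojourn} over dyadic $\ell\ge r+|\xi_s|$ gives
\[
\int_I\frac{\one_{|\xi_u|\ge|\xi_s|}\,du}{(r+|\xi_u|)^2}\le\frac C{(r+|\xi_s|)|\dot\xi_s|},\qquad\text{so that}\qquad
\Omega^2\le C+C\int_0^T\frac{ds}{(r+|\xi_s|)^3|\dot\xi_s|}.
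\]
Finally, $\int(r+|x-x'|)^{-3}|v-v'|^{-1}f^r_s(z')\,dz'\le C\log(1/r)$.
\end{proof}

\subsection{Analysis of the backward equation}

Put $\nu_s=\mu^N_s-f^r_s$. A family of continuous fields $a=a^r:[0,t]\times\R^6\to\R^3$ is called \emph{admissible} if, for every $k$, the fields $a_s$ are bounded in $C_b^k$ uniformly in $s$ and $r$, and if $a$ converges uniformly to a field $a^\circ$ as $r\to0$. The field $b$ is admissible. For admissible $a$, define
\[
\cX_t[a]=N\int_0^t\iint K_r(x-x')\cdot a_s(z)\,\nu_s(dz)\,\nu_s(dz')\,ds .
\]

\begin{lemma}\label{first}
Let $\varphi\in C_b^\infty$. Let $\psi^r$ solve \eqref{back} with $(K_r,f^r)$ in place of $(K,f)$ and with $\psi^r_t=\varphi$. Then $\nabla_v\psi^r$ is admissible, $\psi^r$ converges uniformly to the corresponding solution of \eqref{back}, and
\begin{equation}\label{identity}
\la\varphi,\nu_t\ra=\la\psi_0^r,\nu_0\ra+N^{-1}\cX_t[\nabla_v\psi^r].
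\end{equation}
\end{lemma}

\begin{proof}
After an integration by parts, the nonlocal term of the equation is $\int K_r(x'-x)\cdot(b_s\psi_sf_s^r)(z')\,dz'$. By Lemma \ref{regular} and \eqref{Kbounds}, this operator is uniformly bounded on each $C_b^k$, and it converges in operator norm on $C_b^0$ as $r\to0$. Duhamel's formula along $Z$ and Gronwall's lemma give existence, uniqueness, uniform $C^k_b$ bounds and uniform convergence. The gradients converge by interpolation.

Since $K_r(0)=0$, the measure $\mu^N$ is a weak solution of the equation for $f^r$. Therefore
\[
\frac d{ds}\la\psi^r,\nu\ra=\la(\partial_s+v\cdot\nabla_x+E\cdot\nabla_v)\psi^r,\nu\ra+\la(K_r*\nu)\cdot\nabla_v\psi^r,f^r\ra+\la(K_r*\nu)\cdot\nabla_v\psi^r,\nu\ra .
\]
The first two terms cancel by the equation for $\psi^r$.
\end{proof}

\begin{lemma}\label{Liouville}
Let $R_s=\sum_l\big[\log f_0(z_l(0))-\log f^r_s(z_l(s))\big]$. Then $R_s=\cX_s[b]$ and $H(F^N_s|(f^r_s)^{\otimes N})=\bE R_s$. For every $A\in\R$ and every measurable $g\ge0$,
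\begin{equation}\label{domination}
\bE\big[\one_{R_s\le A}\,g(z_1(s),\dots,z_N(s))\big]\le e^A\int g\,(f^r_s)^{\otimes N}.
\end{equation}
\end{lemma}

\begin{proof}
The equation for $f^r$ gives $\dot R_s=N\la(K_r*\nu_s)\cdot b_s,\mu^N_s\ra$. We may replace $\mu^N_s$ by $\nu_s$ here, because $\int b_sf^r_s\,dv=0$. By Liouville's theorem, $e^{R_s}$ is the ratio $F^N_s/(f^r_s)^{\otimes N}$ evaluated at the configuration at time $s$. This gives the other two statements.
\end{proof}

\section{Higher order backward equations}\label{higher}

\subsection{Definitions and notations for the iteration}

We describe the particles by their labels $Y_l(s)=Z_s^{-1}(z_l(s))$. The $Y_l(0)$ are independent with law $f_0$, and
\begin{equation}\label{labels}
\dot Y_l=\frac1N\sum_{l'}G_s(Y_l,Y_{l'}),\qquad G_s(y,y')=(\nabla Z_s(y))^{-1}\big(0,\;K_r(\xi_s)-E_s(X_s(y))\big).
\end{equation}
The field $G_s$ is divergence free in $y$, since $Z_s$ preserves volume. Consequently, for $u\in C_b^1$,
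\begin{equation}\label{parts}
\int G_s(y,y')\cdot\nabla u(y)\,f_0(dy)=\int W_s(y,y')\,u(y)\,f_0(dy),
\end{equation}
where
\[
W_s(y,y')=-G_s(y,y')\cdot\nabla\log f_0(y)=b_s(Z_s(y))\cdot\big(K_r(\xi_s)-E_s(X_s(y))\big).
\]
Both $G_s$ and $W_s$ have mean zero in $y'$ under $f_0$. For an admissible field $a$, we also put
\[
\Xi^a_s(y,y')=\tfrac12K_r(\xi_s)\cdot\big(a_s(Z_s(y))-a_s(Z_s(y'))\big).
\]

\begin{definition}[Kernels and their statistics]
A \emph{kernel of order $m\ge0$} is a bounded function $g$ of $m$ labels $y_1,\dots,y_m$. Let $\sE_i$ denote integration of $y_i$ against $f_0$, and let $\Pi$ be the product of the operators $1-\sE_i$ over all variables of the kernel. A kernel is \emph{centred} if $\Pi g=g$. We set
\[
S(g)=N^{-m/2}\sum_{l_1,\dots,l_m\text{ distinct}}g(Y_{l_1},\dots,Y_{l_m}),
\]
with $S(g)=g$ for $m=0$. We write $S_s(g)$ for the value at $Y(s)$.
\end{definition}

The statistic $S(g)$ does not depend on the ordering of the variables of $g$. Write $\sE_J=\prod_{i\in J}\sE_i$ and regard $\sE_Jg$ as a kernel of order $m-|J|$. Expanding $\prod_i((1-\sE_i)+\sE_i)$ and counting indices gives Hoeffding's decomposition
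\begin{equation}\label{Hoeffding}
S(g)=\sum_{J\subset\{1,\dots,m\}}c_J\,N^{|J|/2}\,S(\Pi\sE_Jg),\qquad c_J=\frac{(N-m+|J|)!}{(N-m)!\,N^{|J|}}=1+O(1/N).
\end{equation}

\begin{definition}[Norms]
For $J\subset\{1,\dots,m\}$, let $\|g\|_J$ be the supremum, over the variables in $J$, of the $L^2$ norm of $g$ in the other variables with respect to the product of copies of $f_0$. We set
\[
\|g\|_*=\max_JN^{-|J|/2}\|g\|_J,\qquad \tn g=\max_JN^{-(|J|-1)_+/2}\|g\|_J .
\]
For smooth $g$, let $[g]_k=\max_{|\alpha|\le k}r^{|\alpha|}|\partial^\alpha g|$, which is again a function of $m$ labels. A \emph{source} on $[0,t]$ is a family of centred kernels $\Gamma_s$ whose label derivatives of all orders are bounded, and continuous in $s$. Its norm is
\[
\|\Gamma\|_{(k)}=\Big|\!\Big|\!\Big|\int_0^t[\Gamma_s]_k\,ds\Big|\!\Big|\!\Big| .
\]
\end{definition}

Note that the time integral is taken before the norm. We have $\|g\|_*\le\tn g$. Each $\sE_i$ is a contraction for both norms, whether or not the integrated variable is kept, so $\Pi$ costs at most a factor $2^m$. By Lemma \ref{regular} and \eqref{Kbounds},
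\begin{equation}\label{pointwise}
[G_s]_k+[W_s]_k\le C\omega_s,\qquad [\Xi_s^a]_k\le C\omega_s\big(r+\min(1,|\xi_s|+|\dot\xi_s|)\big).
\end{equation}
By \eqref{arc}, it follows that $\int_0^t[\Xi^a_s]_k\,ds\le C\min(\Omega,1/r)$. Since $r\ge N^{-1/2}$, \eqref{Omega} gives
\begin{equation}\label{start}
\|\Pi\Xi^a\|_{(k)}\le CL .
\end{equation}

We shall multiply kernels by functions of two labels. Let $\varpi\ge0$ be a symmetric kernel of order two, and put $\varpi_{ij}=\varpi(y_i,y_j)$ and $\lambda=\sup_y\|\varpi(y,\cdot)\|_{L^2(f_0)}$.

\begin{lemma}\label{products}
For a kernel $M$ of order $m$ and distinct $i,j\le m$,
\begin{align}
\tn{\varpi_{i,m+1}M}&\le(\lambda+N^{-1/2}\|\varpi\|_\infty)\tn M,&\|\varpi_{i,m+1}M\|_*&\le(\lambda+N^{-1}\|\varpi\|_\infty)\tn M,\label{new}\\
\tn{\varpi_{ij}M}&\le\|\varpi\|_\infty\tn M,&\|\varpi_{ij}M\|_*&\le(N^{1/2}\lambda+N^{-1/2}\|\varpi\|_\infty)\tn M,\label{old}\\
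\tn{\sE_j(\varpi_{ij}M)}&\le\lambda\tn M,&\tn{\sE_i\sE_j(\varpi_{ij}M)}&\le\lambda\tn M.\label{lost}
\end{align}
\end{lemma}

\begin{proof}
If $m+1\notin J$, integration in $y_{m+1}$ gives $\|\varpi_{i,m+1}M\|_J\le\lambda\|M\|_J$. If $m+1\in J$ and $i\notin J$, integration in $y_i$ gives the bound $\lambda\|M\|_{J'}$, where $J'$ is $J$ with $m+1$ replaced by $i$. If both belong to $J$, then $|J|\ge2$ and we use the bound $\|\varpi\|_\infty\|M\|_{J\setminus\{m+1\}}$. Comparing the weights gives \eqref{new}.

The first part of \eqref{old} is clear. For the second part, use the bound $\|\varpi\|_\infty\|M\|_J$ if $\{i,j\}\subset J$, and the bound $\lambda\|M\|_{J\cup\{i,j\}}$ otherwise. Finally, \eqref{lost} is the Cauchy--Schwarz inequality in the integrated variables.
\end{proof}

\subsection{Analysis of the higher order backward equations}

For a centred kernel $h$ of order $m$, define
\[
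\cB_sh=\sum_{i=1}^m\int W_s(y,y_i)\,h(y_1,\dots,y_{i-1},y,y_{i+1},\dots,y_m)\,f_0(dy),\qquad
\cD_sh=\sum_{i\ne j}\sE_i\sE_j\big(W_s(y_i,y_j)\,h\big).
\]
These are centred kernels, of orders $m$ and $m-2$ respectively, with $\cD_sh=0$ if $m=1$. The \emph{corrector} of a source $\Gamma$ of order $m\ge1$ is the solution of
\begin{equation}\label{corrector}
\partial_sh_s+\cB_sh_s=-\Gamma_s,\qquad h_t=0 .
\end{equation}
This is the backward linearised equation in each of the $m$ variables, written in labels.

\begin{lemma}\label{solve}
The corrector exists, is centred, and satisfies $\tn{\sup_{s\le t}[h_s]_k}\le C\|\Gamma\|_{(k)}$.
\end{lemma}

\begin{proof}
For fixed $N$, the operator $\cB_s$ is bounded on each $C^k_b$ and preserves centring, so Picard iteration gives the solution. Let $M_s=\sup_{u\in[s,t]}[h_u]_k$. By \eqref{pointwise},
\[
M_s\le\int_0^t[\Gamma_u]_k\,du+C\sum_i\int_s^t\!\!\int\omega_u(y,y_i)\,M_u(\dots,y,\dots)\,f_0(dy)\,du .
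\]
By the first part of \eqref{Omega}, the integral operator in $y$ is bounded for each norm $\|\cdot\|_J$. This follows from Schur's test if $i\notin J$, and from Minkowski's inequality if $i\in J$. Gronwall's lemma concludes the proof.
\end{proof}

From now on,
\[
\varepsilon=N^{\beta-4/9},\qquad q=\max(r,N^{-1/9}).
\]
Since $\beta<4/9$, we have $\varepsilon\to0$, and a direct computation shows that
\begin{equation}\label{small}
\frac1{N^{1/2}r},\qquad\frac1{Nr^2q},\qquad\frac{q^{3/2}}{N^{1/2}r^{3/2}},\qquad\frac1{N^{3/2}r^3}\qquad\text{are all at most }\varepsilon .
\end{equation}

\begin{proposition}[One step of the iteration]\label{step}
Let $\Gamma$ be a source of order $m\ge1$ with corrector $h$, and let $\eta=\|\Gamma\|_{(k)}$, where $k\ge1$. Then, along every solution of \eqref{labels},
\begin{equation}\label{onestep}
\int_0^tS_s(\Gamma_s)\,ds=S_0(h_0)+\int_0^tS_s(\cD_sh_s)\,ds+\sum_{\Gamma'}\int_0^tS_s(\Gamma'_s)\,ds+\sum_g\int_0^tS_s(g_s)\,ds .
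\end{equation}
The two sums have boundedly many terms. The $\Gamma'$ and the $g$ are deterministic sources of order at most $m+1$, and
\[
\|h_0\|_*\le C\eta,\qquad\|\cD h\|_{(k)}\le CL\eta,\qquad\|\Gamma'\|_{(k-1)}\le CL\varepsilon\eta,\qquad\sup_s\|g_s\|_*\le C\varepsilon\eta .
\]
In addition, $\|\cD_sh_s\|_*+\|\Gamma'_s\|_*\le Cr^{-3}\eta$ for every $s$.
\end{proposition}

\begin{proof}
Let $M=\sup_s[h_s]_k$. Then $\tn M\le C\eta$ and $[\nabla h_s]_{k-1}\le CM/r$. Write $G_{ij}=G_s(y_i,y_j)$. In \eqref{labels}, the index $l'$ either is new or is one of $l_1,\dots,l_m$. Hence
\[
\frac d{ds}S_s(h_s)=S_s(\partial_sh)+N^{-1/2}\sum_{i\le m}S_s(G_{i,m+1}\cdot\nabla_ih)+N^{-1}\sum_{i,j\le m}S_s(G_{ij}\cdot\nabla_ih).
\]
We apply \eqref{Hoeffding} to the last two sums. The kernel $G_{i,m+1}\cdot\nabla_ih$ has mean zero in every variable except $y_i$. By \eqref{parts}, its average in $y_i$ is the $i$th term of $\cB_sh$, after $y_{m+1}$ is renamed $y_i$. The kernel $G_{ij}\cdot\nabla_ih$ has mean zero in every variable except $y_i$ and $y_j$. For $i\ne j$, its average in both is the $(i,j)$ term of $\cD_sh$, again by \eqref{parts}. Therefore the derivative of $S_s(h_s)$ equals $S_s(\partial_sh+\cB_sh)+S_s(\cD_sh)$ plus the statistics of the following kernels, with bounded coefficients:
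\begin{enumerate}[(a)]
\item $N^{-1/2}\,\Pi(G_{i,m+1}\cdot\nabla_ih)$;
\item $N^{-1}\,\Pi(G_{ij}\cdot\nabla_ih)$, for $i\ne j$;
\item $N^{-1/2}\,\Pi\sE_i(G_{ij}\cdot\nabla_ih)$ and $N^{-1/2}\,\Pi\sE_j(G_{ij}\cdot\nabla_ih)$, for $i\ne j$;
\item $N^{-1}\,\Pi(G_{ii}\cdot\nabla_ih)$, $N^{-1/2}\,\sE_i(G_{ii}\cdot\nabla_ih)$, $N^{-1}\cB_sh$ and $N^{-1}\cD_sh$.
\end{enumerate}
The last two kernels in (d) come from $c_J-1$. Integrating in time and using \eqref{corrector} gives an identity of the form \eqref{onestep}. It remains to sort and estimate these kernels.

We have $\int_0^t[\cD_sh_s]_k\,ds\le C\sum_{i\ne j}\sE_i\sE_j(\Omega_{ij}M)$. By \eqref{lost} and \eqref{Omega}, this gives $\|\cD h\|_{(k)}\le CL\eta$. In the same way, the kernels (c) have $(k-1)$-norm at most $CN^{-1/2}r^{-1}L\eta$. Since $K_r(0)=0$, the function $y\mapsto G_s(y,y)$ has bounded derivatives of all orders. So the kernels (d) obey the same bound. We count (c) and (d) among the $\Gamma'$.

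In (a) and (b), split $G=G^\sharp+G^\flat$, with $G^\flat_s=\theta(\dot\xi_s/q)G_s$. Here $\theta$ is smooth, equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Since $q\ge r$,
\[
[G_s^\sharp]_k\le C\omega_s\one_{|\dot\xi_s|\ge q},\qquad|G_s^\flat|\le C\omega_s\one_{|\dot\xi_s|\le2q}.
\]

The parts containing $G^\sharp$ are counted among the $\Gamma'$. Apply Lemma \ref{products} with $\varpi=\int_0^t\omega_s\one_{|\dot\xi_s|\ge q}\,ds$. By Lemma \ref{encounters}, $\lambda\le CL$ and $\|\varpi\|_\infty\le C/(rq)$. The $(k-1)$-norms for (a) and (b) are thus at most
\[
\frac C{N^{1/2}r}\Big(L+\frac1{N^{1/2}rq}\Big)\eta\qquad\text{and}\qquad\frac C{Nr^2q}\,\eta .
\]

The parts containing $G^\flat$ are the kernels $g$. Apply Lemma \ref{products} at a fixed time, with $\varpi=\omega_s\one_{|\dot\xi_s|\le2q}$. Now $\lambda\le Cq^{3/2}r^{-1/2}$ and $\|\varpi\|_\infty\le Cr^{-2}$. For both (a) and (b), we obtain
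\[
\|g_s\|_*\le C\Big(\frac{q^{3/2}}{N^{1/2}r^{3/2}}+\frac1{N^{3/2}r^3}\Big)\eta .
\]
The announced bounds follow from \eqref{small}. Finally, each of $\cD_sh_s$ and $\Gamma'_s$ is bounded pointwise by $Cr^{-3}$ times a sum of averages of $M$. This gives the last statement.
\end{proof}

\subsection{Connection with the particle system}

The next lemma is a crude form of the moment inequalities of Gin\'e, Lata{\l}a and Zinn \cite{GLZ}. We include its proof.

\begin{lemma}\label{moments}
Let $g$ be a centred kernel of order $m$ and let $p\ge\log N$. Then $\|S_0(g)\|_{L^p}\le Cp^m\|g\|_*$. Moreover, for $s\le T$,
\begin{equation}\label{static}
\|\one_{R_s\le p}\,S_s(g)\|_{L^p}\le Cp^m\|g\|_* .
\end{equation}
\end{lemma}

\begin{proof}
Assign each particle index, independently and uniformly, to one of $m$ groups $I_1,\dots,I_m$. The sum over distinct indices is $m^m$ times the expectation of the sum over $I_1\times\dots\times I_m$. It therefore suffices to prove that, for disjoint groups,
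\[
\Big\|\sum_{I_1\times\dots\times I_m}g\Big\|_{L^p}\le(Cp)^m\sum_JN^{(m-|J|)/2}\|g\|_J .
\]
We do so by induction on $m$, for kernels with values in any Hilbert space $\mathcal H$.

Write the sum as $\sum_{l\in I_m}\zeta(Y_l(0))$, where the function $\zeta$ depends on the other groups only. Conditionally on these groups, the terms are independent and centred. Rosenthal's inequality in Hilbert space, whose constant is $O(p)$ \cite[Theorem 4.1]{Pinelis}, bounds the $L^p$ norm by
\[
Cp\Big(N^{1/2}\big\|\,\|\zeta\|_{L^2(f_0;\mathcal H)}\big\|_{L^p}+N^{1/p}\sup_y\|\zeta(y)\|_{L^p}\Big).
\]
Here $N^{1/p}\le e$. The induction hypothesis in $L^2(f_0;\mathcal H)$ bounds the first term and yields the sets $J\not\ni m$. The induction hypothesis in $\mathcal H$ bounds the second term and yields the sets $J\ni m$.

Under $(f^r_s)^{\otimes N}$, the labels are independent with law $f_0$. So \eqref{static} follows from \eqref{domination} with $A=p$.
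\end{proof}

For an admissible field $a$, let $h$ be the corrector of $\Pi\Xi^a$ on $[0,t]$. Define the deterministic quantity
\begin{equation}\label{coefficient}
\cC_t[a]=\int_0^t\Big(\int(\Pi\Xi^a_s)(y,y)\,f_0(dy)+2\,(\Xi^b_s,h_s)\Big)ds,
\end{equation}
where $(\cdot,\cdot)$ is the scalar product of $L^2(f_0\otimes f_0)$. It depends on $N$ only through $r$.

\begin{theorem}\label{quadratic}
Let $0<\delta<4/9-\beta$. For every admissible $a$ and every $t\le T$,
\[
\big\|\cX_t[a]-\cC_t[a]-S_0(h_0)\big\|_{L^2}\le CN^{-\delta}.
\]
Moreover, $|\cC_t[a]|\le CL^2$, $\bE S_0(h_0)=0$ and $\|S_0(h_0)\|_{L^2}\le CL$.
\end{theorem}

\begin{proof}
Let $A=(\log N)^5$ and $\tau=\inf\{s:R_s\ge A\}$.

\emph{Step 1: the first corrector.} Symmetrising the definition of $\cX_t[a]$ gives
\[
\cX_t[a]=\int_0^t\frac1N\sum_{l,l'}(\Pi\Xi_s^a)(Y_l,Y_{l'})\,ds=\int_0^t\Big(S_s(\Pi\Xi^a_s)+\int u_s\,f_0(dy)+N^{-1/2}S_s(\Pi u_s)\Big)ds,
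\]
where $u_s(y)=(\Pi\Xi_s^a)(y,y)$. The function $u_s$ is bounded by $C$, because $\Xi^a_s(y,y)=0$ and the marginals of $\Xi^a_s$ are bounded by \eqref{Omega}.

Apply Proposition \ref{step} to $\Pi\Xi^a$, whose norm is at most $CL$ by \eqref{start}. The kernel $W_s(y,y')+W_s(y',y)-2\Xi^b_s(y,y')$ is a sum of functions of one variable, and $h_s$ is centred. Hence $\cD_sh_s=2(\Xi^b_s,h_s)$. This produces the terms $\cC_t[a]+S_0(h_0)$, with $|\cC_t[a]|\le CL^2$ and $\|h_0\|_*\le CL$. The mean and variance of $S_0(h_0)$ are as stated, by independence.

\emph{Step 2: iteration.} Apply Proposition \ref{step} to each new source $\Gamma'$ of positive order. Then apply it to their descendants $\Gamma'$ and $\cD h$ of positive order, and so on. A step to $\Gamma'$ gains a factor $\varepsilon$ and raises the order by at most one. A step to $\cD h$ lowers the order by two.

If a source of generation $n$ involves $j$ steps of the first kind, its order is at most $2+j-2(n-j)$. So $j\ge(2n-2)/3$, and its norm is at most $CL^{n+1}\varepsilon^j$. Fix $n$, depending only on $\beta$, such that $r^{-3}\varepsilon^{(2n-2)/3}\le\varepsilon$. Start with $k=n+1$ derivatives and stop at generation $n+1$. By the last statement of Proposition \ref{step}, the sources of that generation satisfy $\|\Gamma_s\|_*\le CL^{n+1}\varepsilon$ for every $s$.

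All the sources considered in this step have $j\ge1$. Thus
\[
\mathcal R_t:=\cX_t[a]-\cC_t[a]-S_0(h_0)
\]
is a sum of boundedly many terms of three types:
\begin{itemize}
\item constants bounded by $CL^{n+1}\varepsilon$, which come from sources of order zero;
\item statistics $S_0(g)$, with $\|g\|_*\le CL^{n+1}\varepsilon$;
\item integrals $\int_0^tS_s(g_s)\,ds$, with $\sup_s\|g_s\|_*\le CL^{n+1}\varepsilon$.
\end{itemize}
All these kernels are centred and have bounded order. On $\{\tau\ge t\}$, we have $R_s\le A$ for all $s\le t$. Lemma \ref{moments} with $p=A$ and Minkowski's inequality therefore give
\begin{equation}\label{stopped}
\|\one_{\tau\ge t}\,\mathcal R_t\|_{L^A}\le\varepsilon(\log N)^C\le N^{-\delta}.
\end{equation}

\emph{Step 3: removal of the stopping time.} Take $a=b$, so that $\cX_t[a]=R_t$. Lemma \ref{moments} with $p=(\log N)^2$ gives $\|S_0(h_0)\|_{L^p}\le C(\log N)^{9/2}$. Also $|\cC_t[b]|\le C\log N$. Markov's inequality and \eqref{stopped} yield, for each fixed $t\le T$,
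\[
\bP(\tau\ge t,\ R_t\ge A-1)\le2e^{-(\log N)^2}.
\]
Now $|\dot R_s|\le CNr^{-2}\le CN^2$. So if $\tau\le T$, the event above occurs at the last multiple of $N^{-3}$ not exceeding $\tau$. Hence $\bP(\tau\le T)\le CN^3e^{-(\log N)^2}$.

For any admissible $a$, we have the deterministic bound $|\mathcal R_t|\le CN^2$. The event $\{\tau\le T\}$ therefore makes a negligible contribution to $\|\mathcal R_t\|_{L^2}$, and \eqref{stopped} completes the proof.
\end{proof}

\section{Asymptotics of the weak error}\label{last}

\subsection{Analysis of the first coefficient}

The Landau operator accounts for each encounter separately. We first show that, under \Foc, almost no pair of characteristics meets twice.

\begin{lemma}\label{twice}
Assume \Foc, and fix $s<T$ and $x$. For almost every $(v,v')$, we have $X^\circ(u;s,x,v)\ne X^\circ(u;s,x,v')$ for all $u\in(s,T]$.
\end{lemma}

\begin{proof}
Write $X(u,v)=X^\circ(u;s,x,v)$ and $J(u,v)=\partial_vX(u,v)$. For fixed $v$, the times $u>s$ at which $\det J(u,v)=0$ are isolated. Indeed, $\nabla E^\circ$ is symmetric, so $J^{\mathsf T}\dot J=\dot J^{\mathsf T}J$. At such a time $u_0$, the matrix $\dot J$ therefore maps the kernel of $J$ bijectively onto the orthogonal complement of the range of $J$. It follows that $\det J\sim c(u-u_0)^{\dim\ker J}$ with $c\neq0$.

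Suppose that $X(u,v)=X(u,v')$ with $v\ne v'$. The relative velocity $w=\partial_uX(u,v)-\partial_uX(u,v')$ is nonzero, by uniqueness of characteristics. By the implicit function theorem, all such meetings lie on countably many $C^1$ graphs $u=u(v,v')$. On each graph, the $v$-derivative of $X(u(v,v'),v)-X(u(v,v'),v')$ vanishes almost everywhere on the zero set of this function. At those points $J(u,v)=-w\otimes\nabla_vu$, which is singular.

So, outside a null set of pairs, a meeting can occur only at one of countably many times determined by $v$. For each $v$ and each such time $u$, the set $\{v':X(u,v')=X(u,v)\}$ is null by \Foc. Fubini's theorem concludes the proof.
\end{proof}

\begin{proposition}[The Coulomb logarithm]\label{logarithm}
Assume \Foc. For every admissible $a$,
\[
\lim_{r\to0}\frac{\cC_t[a]}{\log(1/r)}=\pi\int_0^t\iiint\big(a_s^\circ-(a_s^\circ)'\big)\cdot\sM(v-v')\big(b_s^\circ-(b_s^\circ)'\big)f_sf_s'\,dx\,dv\,dv'\,ds .
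\]
\end{proposition}

\begin{proof}
\emph{Step 1: collective effects are of lower order.} Write $h=h^0+h^1$, where
\[
h^0_s=\int_s^t\Pi\Xi^a_u\,du,\qquad h^1_s=\int_s^t\cB_uh_u\,du .
\]
Regard $\omega_s$ as an integral operator on $L^2(f_0)$. Its square has a kernel bounded by $C(1+|\xi_s|^{-1})$, which lies in a bounded subset of $L^2(f_0\otimes f_0)$. So $\omega_s$ is bounded in the Schatten class of exponent $4$. By H\"older's inequality for Schatten norms, the compositions $\omega_s\omega_u$ are bounded in Hilbert--Schmidt norm.

Since $|W_s|\le C\omega_s$ and $|\Pi\Xi^a_u|\le C\omega_u$, we obtain $\|\cB_sh^0_s\|_{L^2}\le C$. The operator $\cB_s$ is bounded on $L^2$ by Schur's test. Gronwall's lemma then gives $\|h^1_s\|_{L^2}+\|\cB_sh_s\|_{L^2}\le C$. By Fubini's theorem and \eqref{Omega},
\[
\Big|\int_0^t(\Xi^b_s,h^1_s)\,ds\Big|=\Big|\int_0^t\Big(\int_0^u\Xi^b_s\,ds,\ \cB_uh_u\Big)du\Big|\le CL .
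\]
The first term of \eqref{coefficient} and the marginals of $\Xi^a$, $\Xi^b$ are bounded. Hence
\begin{equation}\label{direct}
\cC_t[a]=2\iint_{0<s<u<t}(\Xi^b_s,\Xi^a_u)\,ds\,du+O(L).
\end{equation}

\emph{Step 2: dyadic distances.} Let $n=\lfloor\log_2(1/r)\rfloor$. Partition $\R^3$ into the sets
\[
\mathcal A_0=\{|\xi|>\tfrac12\},\qquad\mathcal A_j=\{2^{-j-1}<|\xi|\le2^{-j}\}\quad(1\le j<n),\qquad\mathcal A_n=\{|\xi|\le2^{-n}\}.
\]
Let $I_{ij}$ be the part of the main term of \eqref{direct} in which $\xi_s\in\mathcal A_i$ and $\xi_u\in\mathcal A_j$. Put
\[
\kappa_j=\int_0^t\big(|\Xi^a_s|+|\Xi^b_s|\big)\one_{\xi_s\in\mathcal A_j}\,ds .
\]
By \eqref{pointwise} and \eqref{arc}, we have $\|\kappa_j\|_\infty\le C2^j$. Since the spatial density is bounded, $\|\kappa_j\|_{L^1(f_0\otimes f_0)}\le C2^{-j}$. Therefore
\begin{equation}\label{almost}
|I_{ij}|\le2(\kappa_i,\kappa_j)\le C2^{-|i-j|}.
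\end{equation}

Fix $d\in\mathbb Z$ and let $i\to\infty$ and $n-i\to\infty$. With $\ell=2^{-i}$, this means $\ell\to0$ and $r/\ell\to0$. Parametrise the two characteristics by their states $(x,v)$ and $(x-\ell\zeta,v')$ at time $s$, with $\frac12<|\zeta|\le1$. Then
\[
I_{i,i+d}=2\int_0^tds\int dx\,dv\,dv'\,d\zeta\;f^r_s(x,v)f^r_s(x-\ell\zeta,v')\,\big(\ell^2\,\Xi^b_s\big)\Big(\ell\int_s^t\Xi^a_u\one_{\xi_u\in\mathcal A_{i+d}}\,du\Big).
\]
The two factors in brackets are bounded by $C$ and $C2^d$. So the integrand is dominated by an integrable function.

Fix $(s,x,v,v')$ with $w=v-v'\ne0$, outside the null set of Lemma \ref{twice}. Since $Z\to Z^\circ$, for each $\sigma>0$ the distance $|\xi_u|$ stays bounded away from zero on $[s+\sigma,t]$ in the limit. These times eventually do not contribute. Near time $s$,
\[
\xi_u=\ell\zeta+(u-s)w+O\big((u-s)^2(\ell+(u-s)|w|)\big).
\]
So only times $u=s+\ell\vartheta$ with $\vartheta$ bounded contribute. Moreover, $\ell^2K_r(\ell\,\cdot)=K_{r/\ell}\to K$ locally uniformly away from the origin. By dominated convergence, $I_{i,i+d}\to I_d^\infty$, where
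\begin{multline*}
I^\infty_d=\frac12\int_0^tds\int dx\,dv\,dv'\,f_sf_s'\int_{\frac12<|\zeta|\le1}d\zeta\;K(\zeta)\cdot\big(b^\circ_s-(b^\circ_s)'\big)\\
\times\int_0^\infty K(\zeta+\vartheta w)\cdot\big(a^\circ_s-(a^\circ_s)'\big)\one_{2^{-d-1}<|\zeta+\vartheta w|\le2^{-d}}\,d\vartheta .
\end{multline*}
Together with \eqref{almost}, this gives $n^{-1}\sum_{i,j}I_{ij}\to\sum_dI^\infty_d$.

\emph{Step 3: the constant.} Summing over $d$ removes the indicator. The resulting integral converges absolutely, because $\int_{1/2<|\zeta|\le1}\int_0^\infty|K(\zeta+\vartheta w)|\,d\vartheta\,d\zeta\le C/|w|$.

Let $e=w/|w|$. For $|\zeta|=1$, put $c=\zeta\cdot e$ and $\zeta_\perp=\zeta-ce$. An elementary integration gives
\[
\int_0^\infty\frac{\zeta+\vartheta w}{|\zeta+\vartheta w|^3}\,d\vartheta=\frac1{|w|}\Big(e+\frac{\zeta_\perp}{1+c}\Big).
\]
By homogeneity and rotational symmetry, for either sign of $K$,
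\[
\int_{\frac12<|\zeta|\le1}K(\zeta)\otimes\int_0^\infty K(\zeta+\vartheta w)\,d\vartheta\,d\zeta=\log2\;\sM(w)\int_{\mathbb S^2}\frac{1-c^2}{2(1+c)}\,d\zeta=2\pi\log2\;\sM(w).
\]
Since $n\log2=\log(1/r)+O(1)$, the proposition follows from \eqref{direct}.
\end{proof}

\subsection{The weak error and the relative entropy}

We can now prove the main result in its full form.

\begin{theorem}\label{main}
Let $T>0$, $0<\beta<4/9$, $r=N^{-\beta}$, $0<\delta<4/9-\beta$ and $t\in[0,T]$. Assume \Soft{} and \Reg.
\begin{enumerate}[(i)]
\item For $\varphi\in C_b^\infty$, with $\psi^r$ as in Lemma \ref{first} and $\cC_t$ as in \eqref{coefficient},
\[
\bE\la\varphi,\mu^N_t\ra=\la\varphi,f^r_t\ra+\frac{\cC_t[\nabla_v\psi^r]}N+O(N^{-1-\delta}),\qquad
H\big(F^N_t\,\big|\,(f_t^r)^{\otimes N}\big)=\cC_t[b]+O(N^{-\delta}).
\]
Both coefficients are $O(\log N)$, and $\bE\Phi(\mu^N_t)-\Phi(f^r_t)=O(N^{-1}\log N)$.
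\item The fluctuation $\sqrt N\la\varphi,\mu^N_t-f^r_t\ra$ converges in law to a centred Gaussian variable. Its variance is the variance of $\lim_{r\to0}\psi^r_0$ under $f_0$.
\item If \Foc{} also holds, then \eqref{weak} and \eqref{entropy} hold. Moreover, $R_t/\log N\to\beta\int_0^tD(f_s)\,ds$ in $L^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take expectations in \eqref{identity} and in $R_t=\cX_t[b]$. Since $\bE\la\psi^r_0,\nu_0\ra=0$, Theorem \ref{quadratic} gives the two expansions in (i) and the bounds on their coefficients.

The same theorem gives $\|\cX_t[\nabla_v\psi^r]\|_{L^2}\le C\log N$. Hence, by \eqref{identity},
\[
\sqrt N\la\varphi,\nu_t\ra=\sqrt N\la\psi^r_0,\nu_0\ra+O_{L^2}(N^{-1/2}\log N).
\]
The first term on the right is a normalised sum of independent variables, and $\psi^r_0$ converges uniformly. This proves (ii). It also shows that $\bE\la\varphi,\nu_t\ra^2\le C/N$. By Taylor's formula,
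\begin{equation}\label{Taylor}
\bE\Phi(\mu^N_t)-\Phi(f^r_t)=\sum_j\partial_j\mathsf g\big(\la\varphi_1,f^r_t\ra,\dots,\la\varphi_n,f^r_t\ra\big)\,\bE\la\varphi_j,\nu_t\ra+O(1/N).
\end{equation}
This completes the proof of (i).

Assume now \Foc. We have $f'\nabla_vf-f(\nabla_vf)'=-(b^\circ-(b^\circ)')ff'$. Integrating by parts and symmetrising in $(v,v')$ gives
\[
\la\psi_s,Q(f_s)\ra=\pi\iiint\big(\nabla_v\psi_s-(\nabla_v\psi_s)'\big)\cdot\sM(v-v')\big(b_s^\circ-(b_s^\circ)'\big)f_sf_s'\,dx\,dv\,dv' .
\]
Since $\log(1/r)=\beta\log N$, part (i) and Proposition \ref{logarithm} with $a=\nabla_v\psi^r$ prove \eqref{weak} for linear $\Phi$. The general case follows from \eqref{Taylor}, because $f^r_t\to f_t$ and \eqref{back} is linear in its terminal value.

Finally, Proposition \ref{logarithm} with $a=b$ proves \eqref{entropy}. The convergence of $R_t/\log N$ follows from the bound $\|R_t-\cC_t[b]\|_{L^2}\le CL$ of Theorem \ref{quadratic}.
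\end{proof}

\end{document}
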